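\documentclass[12pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{ass}{Assumption}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\1}{\mathbf 1}
\newcommand{\bB}{\mathcal B}
\newcommand{\HS}{\mathrm{HS}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{The Anderson Transition in the Hyperbolic Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the existence of both phases of the Anderson transition for a class of continuum random Schr\"odinger operators $-\Delta+\sigma V$ on $\HH^d$, $d\ge2$. The potential is a bounded alloy with sufficiently many independent bumps in each cell. Below any fixed energy, the spectrum is almost surely purely absolutely continuous when $\sigma$ is small, all the way down to the spectral edge. It is pure point with exponentially decaying eigenfunctions when $\sigma$ is large. The main step is a reverse H\"older inequality for the local density of states, which follows from the local sparsity of its peaks.
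\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The problem and main result}

A random Schr\"odinger operator on a space with enough room is expected to have extended states at weak disorder and localised states at strong disorder. This article addresses that problem on the hyperbolic space $\HH^d$ of curvature $-1$, with $d\ge2$. Put $\rho\triangleq(d-1)/2$, so that $-\Delta$ has spectrum $[\rho^2,\infty)$.

Let $\Gamma$ be a torsion-free cocompact lattice of isometries. We fix $o\in\HH^d$ and identify $x\in\Gamma$ with the point $x\cdot o$. Let $Q\subset B(o,r_0)$ be the Dirichlet domain of $o$. We study
\begin{equation}\label{eq:H}
H=-\Delta+\sigma V,\qquad V=\sum_{x\in\Gamma}\sum_{k\ge0}\omega_{x,k}\,u_k(x^{-1}\,\cdot\,),\qquad\sigma>0 .
\end{equation}

\begin{ass}\label{ass}
The $\omega_{x,k}$ are independent and uniform on $[0,1]$. The $u_k$ are non-negative Borel functions vanishing outside an open ball $\bB$ centred at $o$, with $\sum_k\|u_k\|_\infty<\infty$. In addition:
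\begin{enumerate}
\item[(a)] $u_0\ge1$ on $B(o,r_0+1)$;
\item[(b)] there is a non-empty open set $O\subset\bB$ such that every continuous integrable function $h$ on $\bB$ with $\int u_kh=0$ for all $k\ge1$ vanishes on $O$.
\end{enumerate}
\end{ass}

For example, (b) holds if $u_k=2^{-k}\1_{B_k}$ for $k\geq1$, where the balls $B_k$ form a base for the topology of $O$. The potential $V$ is non-negative and has a deterministic upper bound.

\begin{thm}\label{thm:main}
The spectrum of $H$ is almost surely $[\rho^2,\infty)$. For every $E_1>\rho^2$ there exist $0<\sigma_0<\sigma_1<\infty$ with the following properties.
\begin{enumerate}
\item[(i)] If $\sigma\le\sigma_0$, then almost surely the spectrum in $[\rho^2,E_1)$ is purely absolutely continuous.
\item[(ii)] If $\sigma\ge\sigma_1$, then almost surely the spectrum in $[\rho^2,E_1)$ is pure point, and each corresponding eigenfunction $\varphi$ satisfies $e^{(d-1)d(o,\cdot)}\varphi\in L^2$.
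\end{enumerate}
\end{thm}

\begin{rem}
Condition (b) is needed only for (i), where it prevents two solutions from being orthogonal with respect to every available perturbation. The threshold $\sigma_0$ depends on the $u_k$ only through the upper bound for $V$. The bumps $u_1,u_2,\dots$ may therefore be arbitrarily small. We do not prove (i) for the alloy with the single bump $u_0$.
\end{rem}

\subsection{Background and motivation}

Extended states on regular trees were established by Klein \cite{K98}, with other proofs in \cite{ASW06,FHS07}. Aizenman and Warzel \cite{AW11,AW13} found the mechanism of resonant delocalisation and showed that extended states reach the spectral edge at weak bounded disorder. These proofs use the recursion satisfied by the Green function of a tree.

The closest earlier work is that of Becker and Oltman \cite{BO26}, who treat the hyperbolic square lattice $\mathcal G_{4,5}$ and its products with Euclidean lattices. For bounded densities and weak disorder they obtain absolutely continuous spectrum on a set of positive measure. They obtain intervals for truncated Cauchy laws and their perturbations. Their operators are discrete, and the proof uses the rank-one effect of changing one potential value. On $\mathbb Z^d$ with $d\ge3$, extended states have been announced in \cite{O26}; that result is not used here.

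\medskip
\textit{Main novelty.} To our knowledge, neither phase was known for a continuum operator with stationary disorder on $\HH^d$. In this setting there is no recursion, and local perturbations have infinite rank. Theorem \ref{thm:main}(i) covers the whole interval $[\rho^2,E_1)$, with no exceptional energies. Its proof needs neither a lower bound on tunnelling amplitudes nor a second moment count of resonances.

\medskip
\textit{Related works and sources of the method.} Our geometric setting follows the work of Geng, Wang and Xu \cite{GWX25} on the parabolic Anderson model in $\HH^d$. They show that the high peaks of a random field are locally sparse, even though a large ball contains exponentially many of them. A trajectory travelling a long distance therefore spends most of its journey away from the peaks. A similar sparsity appears here for a different field, the local density of states, and for waves in place of Brownian paths. None of their estimates is imported.

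Our field has no finite range of dependence, so its sparsity is obtained from the spectral gap of the shift action on the environment. This gap also plays a central role in \cite{BO26}. We use spectral averaging in the manner of \cite{SW86,CH94}, and the mass transport principle familiar from percolation. Part (ii) adapts the fractional moment method \cite{AM93,A94} and the resampling idea of \cite{AENSS06}. Other aspects of random potentials on $\HH^d$ are studied in \cite{S89,AAK26}.

\subsection{Outline of the proof}

Let $G(z)=(H-z)^{-1}$ with $z=E+i\eta$. We consider a stationary field $(Y_x)_{x\in\Gamma}$ for which $Y_x^2$ measures the size of $\Im G(z)$ near $x$.

At weak disorder, a solution in one cell can be recovered from its values on about $e^{2\rho n}$ cells at distance $n$, each with weight about $e^{-\rho n}$. A high peak of $Y$ must be fed by these cells. Since peaks are sparse, only a small fraction of them can be peaks as well. Making this quantitative gives
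\begin{equation}\label{eq:intro}
\|Y_o\|_{L^{4/3}(\P)}\le C\big(\|Y_o\|_{L^{2/3}(\P)}+\eta^{1/2}\big)
\end{equation}
uniformly as $\eta\downarrow0$.

Singular spectrum, on the other hand, produces poles of $G(E+i0)$ as a function of the coupling $\omega_{o,0}$. Near such a pole, $Y_o$ exceeds its typical size by a factor $1/|\omega_{o,0}-t|$. This factor is not integrable, which contradicts \eqref{eq:intro}. Condition (b) ensures that the residue cannot vanish.

At strong disorder the sparse objects are the cells where the potential is low. A wave decays between them faster than the volume grows.

\subsection{Comparison with the Euclidean situation}

In $\RR^d$, alloy-type operators are localised near the bottom of the spectrum at every coupling strength. Theorem \ref{thm:main}(i) shows that this fails in $\HH^d$ for the potentials considered here. The difference enters through Lemma \ref{lem:sparse}, which has no amenable counterpart.

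\subsection{Further questions}

It is natural to ask whether (i) holds without condition (b), at all high energies for a fixed $\sigma$, or for the unbounded Gaussian potentials of \cite{GWX25}. Our argument does not settle these questions.

\subsection*{Organisation of the article}

Section \ref{sec:pre} collects geometric and resolvent estimates, and Section \ref{sec:sparse} gives the sparsity estimate. Sections \ref{sec:ac} and \ref{sec:pp} prove the two parts of Theorem \ref{thm:main}. Appendix \ref{sec:app} proves the deterministic spreading estimate used in Section \ref{sec:ac}.

\subsection*{Notation}

Throughout, $z=E+i\eta$ with $E\le E_1$ and $0<\eta\le1$. For $x\in\Gamma$ we put $\chi_x=\1_{xQ}$ and $B_x=B(x,r_0+1)$. Sums over $x,x',y$ run over $\Gamma$. Unmarked norms are $L^2(\HH^d)$ norms or operator norms, and $\|Z\|_p=(\E|Z|^p)^{1/p}$ for random variables. Constants $c,C$ depend only on $d,\Gamma,(u_k)$ and $E_1$, unless indicated by subscripts. We write $\mu_f^\omega$ for the spectral measure of $f$, and $\omega^t$ for the configuration obtained from $\omega$ by setting $\omega_{o,0}=t$.

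\section{Hyperbolic geometry and the resolvent}\label{sec:pre}

\subsubsection*{Horospherical coordinates}

Given a boundary point $\zeta$, there are coordinates $(p,t)\in\RR^{d-1}\times\RR$, with $\zeta$ at $t=+\infty$, in which the metric is $dt^2+e^{-2t}|dp|^2$. In these coordinates
\[
d\mathrm{vol}=e^{-2\rho t}\,dp\,dt,\qquad \Delta=\partial_t^2-2\rho\,\partial_t+e^{2t}\Delta_p ,
\]
and
\begin{equation}\label{eq:dist}
d\big((p,t),(p',t')\big)\le|t-t'|+2\log(1+e^{-t}|p-p'|).
\end{equation}
A ball of radius $r\ge0$ centred at a point of $\Gamma$ contains, up to constant factors, $e^{2\rho r}$ points of $\Gamma$.

We use the \emph{unique continuation property} \cite{Ar57}: on a connected open set, a solution of $\Delta\psi=W\psi$ with $W$ bounded is continuous, and it vanishes identically if it vanishes on a non-empty open subset.

The first assertion of Theorem \ref{thm:main} is standard. Indeed, $H\ge\rho^2$. For any $r,\varepsilon>0$, the event that $V\le\varepsilon$ on $B(o,r)$ has positive probability and depends on finitely many sites. Almost surely it occurs around some point of $\Gamma$, so translates of Weyl sequences for $-\Delta$ give the reverse inclusion of spectra.

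\subsubsection*{Local regularity and averaging}

\begin{lem}\label{lem:ell}
There are Hilbert--Schmidt operators $J_x=J_x\1_{B_x}$, with $\|J_x\|_{\HS}\le C$, such that the following holds. If $\sigma>0$, $\Re z\le E_1$, $\psi$ is in the domain of $H$ and $f=(H-z)\psi$, then
\begin{align}
\|\chi_x\nabla\psi\|&\le C\big(\|\1_{B_x}\psi\|+\|\1_{B_x}f\|\big),\label{eq:cacc}\\
\|\chi_x\psi\|&\le C\big(\|J_x\psi\|+\|\1_{B_x}f\|\big).\label{eq:J}
\end{align}
\end{lem}
\begin{proof}
Let $r_n=r_0+1-2^{-n}$ and $s_n=\|\1_{B(x,r_n)}\psi\|$. Choose cutoffs $\theta_n$ equal to $1$ on $B(x,r_n)$ and supported in $B(x,r_{n+1})$, with $|\nabla\theta_n|\le C2^n$. Since $V\ge0$,
\[
\|\nabla(\theta_n\psi)\|^2=\Re\langle\theta_n^2\psi,-\Delta\psi\rangle+\|\psi\nabla\theta_n\|^2\le C4^ns_{n+1}^2+\|\1_{B_x}f\|^2 .
\]
The case $n=0$ gives \eqref{eq:cacc}.

Let $T$ be the power $-d/2$ of the Dirichlet Laplacian of $B_x$. It is Hilbert--Schmidt by Weyl's law. Splitting the spectrum at $L^2$ gives $\|h\|\le L^d\|Th\|+L^{-1}\|\nabla h\|$ for $h\in H_0^1(B_x)$. Take $h=\theta_n\psi$ and let $L$ be a large constant times $2^n$. Then
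\[
s_n\le C2^{nd}\|T\theta_n\psi\|+2^{-d-2}s_{n+1}+\|\1_{B_x}f\| .
\]
Iteration yields $s_0\le C\sum_n4^{-n}\|T\theta_n\psi\|+2\|\1_{B_x}f\|$. Thus \eqref{eq:J} holds with $J_x\psi=(2^{-n}T\theta_n\psi)_{n\ge0}$.
\end{proof}

\begin{lem}\label{lem:av}
Let $H'$ be self-adjoint, let $u\ge0$ be bounded, and put $A(t)=u^{1/2}(H'+tu-z)^{-1}u^{1/2}$. For every vector $f$ and all Hilbert--Schmidt operators $S,T$,
\begin{align}
\int_\RR\Im\langle f,A(t)f\rangle\frac{dt}{\pi(1+t^2)}&\le\|f\|^2,\label{eq:av1}\\
\int_\RR\|SA(t)T\|_{\HS}^{1/2}\frac{dt}{\pi(1+t^2)}&\le C\|S\|_{\HS}^{1/2}\|T\|_{\HS}^{1/2}.\label{eq:av2}
\end{align}
\end{lem}
\begin{proof}
The function $m(t)=\langle f,A(t)f\rangle$ is bounded and analytic on $\{\Im t\le0\}$. With $v=(H'+tu-z)^{-1}u^{1/2}f$, we have
\[
|\Im t|\,\|u^{1/2}v\|^2\le\Im m(t)\le|m(t)|\le\|f\|\,\|u^{1/2}v\| .
\]
Hence $|m(-i)|\le\|f\|^2$, and the Poisson formula at $-i$ gives \eqref{eq:av1}.

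The same formula applied to $\Re(-im)^{1/2}\ge|m|^{1/2}/\sqrt2$, followed by polarisation, proves \eqref{eq:av2} when $S$ and $T$ have rank one. In general let $\gamma,\gamma'$ be independent complex Gaussian white noises. Equivalence of Gaussian moments gives
\[
\|SAT\|_{\HS}^{1/2}\le C\,\mathbb E\,|\langle S^*\gamma,AT\gamma'\rangle|^{1/2}.
\]
Apply the rank-one bound, and use $\mathbb E\|S^*\gamma\|^2=\|S\|_{\HS}^2$ and $\mathbb E\|T\gamma'\|^2=\|T\|^2_{\HS}$.
\end{proof}

\subsubsection*{Resonant configurations}

We call $\omega$ \emph{regular at $E$} if $\1_\bB G_\omega(E+i\eta)\1_\bB$ converges in norm as $\eta\downarrow0$, and \emph{resonant at $E$} otherwise.

\begin{lem}\label{lem:bv}
\begin{enumerate}
\item[(a)] For every $\omega$ and almost every $E<E_1$, the operator $\1_BG_\omega(E+i\eta)\1_B$ has a compact norm limit for each ball $B$.
\item[(b)] Let $\omega_*$ be regular at $E$, with limit $K$. Suppose that $\omega$ differs from $\omega_*$ only at the site $o$, and put $W=\sigma(V_\omega-V_{\omega_*})$. Then $\omega$ is regular at $E$ if and only if $1+KW$ is injective on $L^2(\bB)$. In that case its limit is $(1+KW)^{-1}K$.
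\item[(c)] Let $f\in L^2(Q)$. The singular part of $\mu_f^\omega$ is carried by the energies at which $\omega$ is resonant. For fixed $\omega_*$ and a fixed Lebesgue null set $N$, we have $\mu_f^{\omega_*^t}(N)=0$ for almost every $t\in[0,1]$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) We use the following theorem \cite[Section 6.1]{Y92}: if $H$ is self-adjoint and $T$ is Hilbert--Schmidt, then $T(H-E-i\eta)^{-1}T^*$ converges in Hilbert--Schmidt norm for almost every $E$. Let $P=\1_{(-\infty,E_1+1]}(H)$. The operator $T=\1_BP$ is Hilbert--Schmidt, because the kernel of $e^{-H}$ is bounded by the heat kernel. The remaining part $G(z)(1-P)$ is analytic near $E$. Compactness follows from Rellich's theorem.

(b) For $\eta>0$, the compressed resolvents satisfy $(1+K_\eta W)K^\omega_\eta=K_\eta$ and $(1-K_\eta^\omega W)(1+K_\eta W)=1$. Let $\eta\downarrow0$ and use the Fredholm alternative.

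(c) The singular part is carried by the set where $\Im\langle f,G(E+i\eta)f\rangle\to\infty$. By \eqref{eq:av1} and Assumption \ref{ass}(a), the measure $\int_0^1\mu_f^{\omega_*^t}dt$ has a bounded Poisson integral, so it is absolutely continuous.
\end{proof}

\section{Sparsity of the peaks of stationary fields}\label{sec:sparse}

A \emph{stationary field} is a family $Z_x(\omega)=Z(x^{-1}\omega)$, $x\in\Gamma$, where $Z$ is a measurable function of the environment. Let $A_rZ$ be the average of $Z_x$ over $\{x\in\Gamma:d(o,x)\le r\}$.

\begin{lem}\label{lem:sparse}
For $Z\in L^2(\P)$ and $r\ge0$,
\begin{equation}\label{eq:sparse}
\|A_rZ-\E Z\|_2\le C(1+r)e^{-\rho r}\|Z\|_2 .
\end{equation}
\end{lem}
\begin{proof}
Choose an orthonormal basis of $L^2([0,1]^{\mathbb N_0})$ containing the constant function. Finite products of its elements over distinct sites form an orthonormal basis of $L^2(\P)$. Since $\Gamma$ is torsion-free, it permutes the non-constant products freely. The mean zero subspace is therefore a direct sum of copies of $\ell^2(\Gamma)$, and it suffices to bound the norm of the ball average on $\ell^2(\Gamma)$.

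We apply Schur's test with $h(x)=e^{\rho t_x}$, where $t_x$ is the $t$-coordinate of $x$. The ball of radius $r$ about $(0,0)$ lies in $\{|t|\le r,\ |p|\le Ce^{(r+t)/2}\}$. Hence
\[
\int_{B((0,0),r)}e^{\rho t}\,d\mathrm{vol}\le C\int_{-r}^re^{\rho t}e^{-2\rho t}e^{\rho(r+t)}dt\le Cre^{\rho r}.
\]
By homogeneity, $\sum_{d(x,x')\le r}h(x')\le C(1+r)e^{\rho r}h(x)$. Dividing by the number of lattice points in the ball proves the claim.
\end{proof}

To see why this expresses sparsity, take $Z=\1_{\mathcal A}$ for a rare event $\mathcal A$, such as the presence of a peak at $o$. Conditionally on $\mathcal A$, the expected proportion of peaks within distance $r$ is then at most $\P(\mathcal A)+C(1+r)e^{-\rho r}$.

\section{Absolutely continuous spectrum at weak disorder}\label{sec:ac}

For $E\in[\rho^2,E_1]$, define
\[
\Psi=\eta^{1/2}G(z),\qquad U(x,y)=\|\chi_x\Psi\chi_y\|,\qquad Y_x=\Big(\sum_yU(x,y)^2\Big)^{1/2}.
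\]
Then $Y$ is a positive stationary field. Apply \eqref{eq:J} to $\psi=\Psi\chi_yg$, take the supremum over unit vectors $g$, and sum the squares over $y$. This gives $Y_x^2\le C(\|J_x\Psi\|_{\HS}^2+\eta)$. Consequently
\begin{equation}\label{eq:Y}
\|\chi_x\Psi\|\le Y_x\le C\big(\|\1_{B_x}\Psi\|+\eta^{1/2}\big)\le C\eta^{-1/2}.
\end{equation}
We write $M_\eta\triangleq\|Y_o\|_{4/3}$ and $m_\eta\triangleq\|Y_o\|_{2/3}$.

\subsection{Proof of Theorem \ref{thm:main}(i)}

We first state the two ingredients. They are proved in the next two subsections.

\begin{prop}\label{prop:RH}
There exist $\sigma_0,C>0$ such that $M_\eta\le C(m_\eta+\eta^{1/2})$ for all $\sigma,\eta\in(0,\sigma_0]$ and $E\in[\rho^2,E_1]$.
\end{prop}

For the second ingredient, write $\omega=(\omega^{\rm out},w)$, where $w=(\omega_{o,k})_{k\ge0}\in[0,1]^{\mathbb N_0}$. A \emph{line} is a set of $w$ on which only $w_0$ varies. Lines are parametrised by $(w_k)_{k\ge1}$ and carry the product measure.

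\begin{prop}\label{prop:pole}
Let $\omega_*=(\omega^{\rm out},w_*)$ be regular at $E$, with limit $K$, and put $W_w=\sigma\sum_k(w_k-w_{*,k})u_k$. Let $Z$ be the set of $w$ for which $(\omega^{\rm out},w)$ is resonant at $E$. Then $Z$ meets each line in an at most countable set. If the lines meeting $Z$ have positive measure, then:
\begin{enumerate}
\item[(a)] $\int\|(1+KW_w)^{-1}K\|\,dw=\infty$;
\item[(b)] $\int\|(1+KW_w)^{-1}\varphi\|\,dw=\infty$ for every non-zero $\varphi\in L^2(\bB)$ that solves $(-\Delta+\sigma V_{\omega_*}-E)\varphi=0$ in $\bB$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
Let $\sigma\le\sigma_0$. Fix $E\in[\rho^2,E_1)$ at which almost every $\omega$ is regular. By Lemma \ref{lem:bv}(a) and Fubini's theorem, almost every $E$ has this property. We claim that
\begin{equation}\label{eq:nores}
\P\big(\omega^t\text{ is resonant at }E\text{ for some }t\in[0,1]\big)=0 .
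\end{equation}
Suppose not. Let $\mathcal A$ be the event, depending only on $\omega^{\rm out}$, that the lines meeting $Z$ have positive measure. Then $\P(\mathcal A)>0$.

\medskip
\emph{Step 1: the two moments are comparable.} By Proposition \ref{prop:pole}(a) and Fatou's lemma, $\E\|\1_\bB G(E+i\eta)\1_\bB\|\to\infty$. By \eqref{eq:Y}, this expectation is at most $C\eta^{-1/2}M_\eta$. Proposition \ref{prop:RH} then gives
\begin{equation}\label{eq:comp}
\eta^{-1/2}m_\eta\to\infty,\qquad M_\eta\le Cm_\eta\quad\text{for small }\eta .
\end{equation}

\emph{Step 2: choice of a configuration.} The Paley--Zygmund inequality for $Y_o^{2/3}$ gives $\P(Y_o\ge m_\eta/3)\ge c$. Apply \eqref{eq:sparse} and Chebyshev's inequality to the indicator of this event. We obtain a radius $R$, independent of small $\eta$, with $\bB\subset B(o,R)$ and such that
\begin{equation}\label{eq:g1}
\max_{d(o,x)\le R}Y_x\ge m_\eta/3
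\end{equation}
has probability at least $1-\P(\mathcal A)/4$. Put $R'=R+r_0+1$. By \eqref{eq:Y}, \eqref{eq:comp} and Markov's inequality, there is $L$ such that
\begin{equation}\label{eq:g2}
\|\1_{B(o,R'+1)}\Psi_\omega\|\le Lm_\eta,\qquad\int\|\1_\bB\Psi_{(\omega^{\rm out},w)}\|\,dw\le Lm_\eta
\end{equation}
also hold with probability at least $1-\P(\mathcal A)/4$.

For each small $\eta$, the intersection of $\mathcal A$, \eqref{eq:g1} and \eqref{eq:g2} thus has probability at least $\P(\mathcal A)/2$. By the reverse Fatou lemma, there is a regular $\omega_*\in\mathcal A$ that satisfies \eqref{eq:g1} and \eqref{eq:g2} along a sequence $\eta_n\downarrow0$.

\medskip
\emph{Step 3: a limiting solution.} Put $z_n=E+i\eta_n$. By \eqref{eq:Y}, \eqref{eq:comp} and \eqref{eq:g1}, there are unit vectors $g_n$ such that
\[
\varphi_n\triangleq m_{\eta_n}^{-1}\eta_n^{1/2}G_{\omega_*}(z_n)g_n
\]
has norm at least $c$ on $B(o,R')$ for large $n$. Its norm on $B(o,R'+1)$ is at most $L$. Moreover, $(H_{\omega_*}-z_n)\varphi_n\to0$ by \eqref{eq:comp}. By interior elliptic estimates and Rellich's theorem, a subsequence converges in $L^2(B(o,R'))$ to a non-zero solution $\varphi$ of $(-\Delta+\sigma V_{\omega_*}-E)\varphi=0$. Its restriction to $\bB$ is non-zero by unique continuation.

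Define $\varphi_{n,w}$ in the same way, with the same $g_n$, using the configuration $(\omega^{\rm out},w)$. The resolvent identity gives
\[
\big(1+\1_\bB G_{\omega_*}(z_n)W_w\big)\1_\bB\varphi_{n,w}=\1_\bB\varphi_n .
\]
For $w\notin Z$ it follows that $\1_\bB\varphi_{n,w}\to(1+KW_w)^{-1}\varphi$. Fatou's lemma and \eqref{eq:g2} yield $\int\|(1+KW_w)^{-1}\varphi\|\,dw\le L$. This contradicts Proposition \ref{prop:pole}(b), and \eqref{eq:nores} follows.

\medskip
\emph{Step 4: conclusion.} Let $N(\omega_*)$ be the set of $E\in[\rho^2,E_1)$ at which some $\omega_*^t$ is resonant. By \eqref{eq:nores} and Fubini's theorem, it is Lebesgue null for almost every $\omega_*$. Let $f\in L^2(Q)$. By Lemma \ref{lem:bv}(c), the singular part of $\mu_f^{\omega_*^t}$ in $[\rho^2,E_1)$ is carried by $N(\omega_*)$, and hence vanishes for almost every $t$.

If $\omega_*$ has law $\P$ and $t$ is independent and uniform, then $\omega_*^t$ has law $\P$. By stationarity the same conclusion holds in every cell. A countable total family of vectors $f$ completes the proof.
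\end{proof}

\subsection{The reverse H\"older inequality -- proof of Proposition \ref{prop:RH}}

For a boundary point $\zeta$, let $(p_x,t_x)$ be the corresponding coordinates of $x\in\Gamma$. With a sufficiently large constant $c_0$, put
\[
\Theta_{\zeta,n}(x,x')=\1_{\{|t_x-t_{x'}-n|\le c_0\}}\big(1+e^{-t_x}|p_x-p_{x'}|\big)^{-2d}.
\]
This kernel does not depend on the choice of coordinates adapted to $\zeta$. It is unchanged when an element of $\Gamma$ is applied simultaneously to $\zeta,x,x'$. The volume formula and \eqref{eq:dist} give
\begin{equation}\label{eq:Theta}
\sum_x\Theta_{\zeta,n}(x,x')\le C,\qquad
\Theta_{\zeta,n}(x,x')\le C\sum_{j\ge0}e^{-dj}\1_{\{d(x,x')\le n+j\}}.
\end{equation}
The first bound says that each cell $x'$ feeds only a bounded number of cells $x$, uniformly in $n$.

\begin{lem}\label{lem:spread}
Let $\delta\in(0,1)$, $n\ge r_0+1$, $\sigma,\eta\le1$ and $E\in[\rho^2,E_1]$. For every boundary point $\zeta$ and every $\psi$ in the domain of $H$, with $f=(H-z)\psi$,
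\begin{align*}
\|\chi_x\psi\|\le{}&C_\delta\,ne^{-\rho n}\sum_{x'}\Theta_{\zeta,n}(x,x')\|\chi_{x'}\psi\|\\
&+\sum_{x'}e^{-3\rho d(x,x')}\Big[\big(C\delta+C_{\delta,n}(\sigma+\eta)\big)\|\chi_{x'}\psi\|+C_{\delta,n}\|\chi_{x'}f\|\Big].
\end{align*}
\end{lem}

The proof is given in Appendix \ref{sec:app}.

\begin{proof}[Proof of Proposition \ref{prop:RH}]
Fix a boundary point $\zeta_0$. For each $y\in\Gamma$, apply Lemma \ref{lem:spread} to $\psi=\Psi\chi_yg$ with the direction $\zeta=y\zeta_0$. Take the supremum over unit vectors $g$, and then the $\ell^2$ norm over $y$. Minkowski's inequality gives
\begin{equation}\label{eq:RH1}
Y_o\le C_\delta ne^{-\rho n}T+\big(C\delta+C_{\delta,n}(\sigma+\eta)\big)\sum_xe^{-3\rho d(o,x)}Y_x+C_{\delta,n}\eta^{1/2},
\end{equation}
where
\[
T^2=\sum_y\Big(\sum_x\Theta_{y\zeta_0,n}(o,x)\,U(x,y)\Big)^2 .
\]
We apply Cauchy--Schwarz to the inner sum with the weights $Y_x^{2/3}$ and $Y_x^{-2/3}$. The second bound in \eqref{eq:Theta} then gives $T^2\le Ce^{2\rho n}DX$, where
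\[
D=\sum_{j\ge0}e^{-j}A_{n+j}(Y^{2/3}),\qquad
X=\sum_{x,y}\Theta_{y\zeta_0,n}(o,x)\,U(x,y)^2\,Y_x^{-2/3}.
\]
Sparsity controls the first factor. By \eqref{eq:sparse},
\[
\|D\|_2\le C\big(m_\eta^{2/3}+ne^{-\rho n}M_\eta^{2/3}\big).
\]
For the second factor, translate each term by $x^{-1}$. This is allowed because the directions $y\zeta_0$ were chosen equivariantly. The first bound in \eqref{eq:Theta} gives
\[
\E X=\sum_{x,y}\Theta_{y\zeta_0,n}(x,o)\,\E\big[U(o,y)^2\,Y_o^{-2/3}\big]\le C\,\E Y_o^{4/3}=CM_\eta^{4/3}.
\]
By H\"older's inequality,
\[
e^{-\rho n}\|T\|_{4/3}\le C\|D\|_2^{1/2}\|X\|_1^{1/2}\le Cm_\eta^{1/3}M_\eta^{2/3}+Cn^{1/2}e^{-\rho n/2}M_\eta .
\]
Taking the $L^{4/3}$ norm in \eqref{eq:RH1}, we obtain
\[
M_\eta\le C_\delta n\,m_\eta^{1/3}M_\eta^{2/3}+\Big(C\delta+C_\delta n^{3/2}e^{-\rho n/2}+C_{\delta,n}(\sigma+\eta)\Big)M_\eta+C_{\delta,n}\eta^{1/2}.
\]
Choose $\delta$, then $n$, and then $\sigma_0$, so that the bracket is at most $1/2$. Since $M_\eta<\infty$ by \eqref{eq:Y}, Young's inequality finishes the proof.
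\end{proof}

\subsection{The poles do not cancel -- proof of Proposition \ref{prop:pole}}

We use the bilinear pairing $(f,g)=\int_\bB fg$. The operator $K$ is compact, symmetric for this pairing, and satisfies $\Im K\ge0$. Also, $(-\Delta+\sigma V_{\omega_*}-E)Kg=g$ in $\bB$. Put $\mathcal K_b=\ker(1+KW_b)$. By Lemma \ref{lem:bv}(b), $b\in Z$ exactly when $\mathcal K_b\ne\{0\}$. Elements of $\mathcal K_b$ solve in $\bB$ the eigenvalue equation of the configuration $(\omega^{\rm out},b)$.

\medskip
\emph{Step 1: structure of the kernels.} If $\psi\in\mathcal K_b$, then $\langle W_b\psi,KW_b\psi\rangle=-\langle W_b\psi,\psi\rangle$ is real. Hence $(\Im K)W_b\psi=0$. Since $K^*$ is the complex conjugate of $K$, it follows that $\bar\psi\in\mathcal K_b$. Thus $\mathcal K_b$ has a real basis. By unique continuation, the form $(\psi,u_0\psi')$ is positive definite on its real elements.

If $\psi\in\mathcal K_b$ and $(1+KW_a)h_a=h$, the symmetry of $K$ gives
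\begin{equation}\label{eq:id}
(\psi,W_bh)=\big(\psi,(W_b-W_a)h_a\big).
\end{equation}
Taking $h=0$ shows that kernels at different points of one line are orthogonal in $L^2(u_0\,d\mathrm{vol})$. A line therefore contains at most countably many points of $Z$.

If $a\notin Z$ and $b\in Z$ are on one line, then each $\psi\in\mathcal K_b$ satisfies
\[
\psi=\sigma(a_0-b_0)(1+KW_a)^{-1}Ku_0\psi .
\]
Hence $\|(1+KW_a)^{-1}K\|$ is at least a positive multiple of $|a_0-b_0|^{-1}$. This proves (a).

\medskip
\emph{Step 2: finiteness forces the residues to vanish.} Suppose that the integral in (b) is finite. It is then finite along almost every line. On such a line, use \eqref{eq:id} with $h=\varphi$ and $a\notin Z$:
\[
|(\psi,W_b\varphi)|\le\sigma|a_0-b_0|\,\|u_0\psi\|\,\|(1+KW_a)^{-1}\varphi\| .
\]
Since $|a_0-b_0|^{-1}$ is not integrable, every point $b\in Z$ on this line satisfies
\begin{equation}\label{eq:nopole}
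(\psi,W_b\varphi)=0\qquad\text{for all }\psi\in\mathcal K_b .
\end{equation}
Let $Z_\ell$ be the set of $b\in Z$ satisfying \eqref{eq:nopole} and $\dim\mathcal K_b=\ell$. For some $\ell\ge1$, the lines meeting $Z_\ell$ have positive measure.

For $k\ge1$, call a set on which only $w_0$ and $w_k$ vary a \emph{$k$-plane}. The intersection of $Z_\ell$ with a $k$-plane has at most countably many isolated points. By Fubini's theorem, the lines through such isolated points form a null set. (The sets involved are Borel, analytic or co-analytic, and hence measurable.) We can therefore choose $a\in Z_\ell$ which, for every $k\ge1$, is an accumulation point of $Z_\ell$ within its $k$-plane.

The kernel of the transpose $1+W_aK$ is $W_a\mathcal K_a$. By \eqref{eq:nopole} and the Fredholm alternative, the equation $(1+KW_a)\varphi_a=\varphi$ has a solution. Adding an element of $\mathcal K_a$, we arrange that
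\begin{equation}\label{eq:orth}
(\psi,u_0\varphi_a)=0\qquad\text{for all }\psi\in\mathcal K_a .
\end{equation}
The function $\varphi_a$ is non-zero, and solves in $\bB$ the eigenvalue equation of $(\omega^{\rm out},a)$.

\medskip
\emph{Step 3: variation in the other directions.} Fix a real non-zero $\psi\in\mathcal K_a$ and an index $k\ge1$. Choose $b_n\in Z_\ell\setminus\{a\}$ in the $k$-plane of $a$ with $b_n\to a$. Write
\[
W_{b_n}-W_a=\varepsilon_n(\alpha_nu_0+\beta_nu_k),\qquad\varepsilon_n>0,\quad\alpha_n^2+\beta_n^2=1 .
\]
Along a subsequence, $(\alpha_n,\beta_n)\to(\alpha,\beta)$. Since $K$ is compact, we may also assume that orthonormal bases of $\mathcal K_{b_n}$ converge to an orthonormal family in $\mathcal K_a$. The dimensions agree, so this family is a basis. Hence there are $\psi_n\in\mathcal K_{b_n}$ with $\psi_n\to\psi$.

Apply \eqref{eq:id} with $b=b_n$ twice: first with $(h,h_a)=(0,\psi)$, and then with $(h,h_a)=(\varphi,\varphi_a)$. The left side is zero in both cases, by \eqref{eq:nopole} in the second. Dividing by $\varepsilon_n$ and passing to the limit gives
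\[
\big(\psi,(\alpha u_0+\beta u_k)\psi\big)=0,\qquad\big(\psi,(\alpha u_0+\beta u_k)\varphi_a\big)=0 .
\]
The first equality implies $\beta\ne0$. The second, with \eqref{eq:orth}, gives $\int u_k\psi\varphi_a=0$.

This holds for every $k\ge1$, so $\psi\varphi_a=0$ on $O$ by Assumption \ref{ass}(b). One of the two continuous factors then vanishes on a non-empty open set. This contradicts unique continuation and proves (b).\qed

\section{Localisation at strong disorder}\label{sec:pp}

The ingredient for this section is the following estimate.

\begin{prop}\label{prop:FM}
There exist $\sigma_1,C>0$ such that, for $\sigma\ge\sigma_1$, all $y\in\Gamma$, $E\le E_1$ and $0<\eta\le1$,
\[
\sum_xe^{\rho d(x,y)}\,\E\|\chi_xG(z)J_y^*\|_{\HS}^{1/2}\le C .
\]
\end{prop}

\subsection{Proof of Theorem \ref{thm:main}(ii)}

If $xQ$ does not meet $B_y$, then \eqref{eq:J} applied to $G(\bar z)\chi_xg$ gives $\|\chi_xG(z)\chi_y\|\le C\|\chi_xG(z)J_y^*\|$. The finitely many remaining $x$ are covered by Lemma \ref{lem:bv}(a). Proposition \ref{prop:FM}, together with the theorems of Fatou and Fubini, shows that almost surely
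\begin{equation}\label{eq:SW}
\liminf_{\eta\downarrow0}\big\|e^{2\rho d(o,\cdot)}G(E+i\eta)\1_\bB\big\|<\infty\qquad\text{for almost every }E<E_1 .
\end{equation}
Let $f\in L^2(Q)$. Since $\Im\langle f,G(z)f\rangle=\eta\|G(z)f\|^2$, the measure $\mu_f$ has no absolutely continuous part below $E_1$.

Fix $\omega_*$ satisfying \eqref{eq:SW}, and write $G_*$ for its resolvent. Let $N$ be the null set of energies at which \eqref{eq:SW} fails or $\omega_*$ is resonant. Put $\omega=\omega_*^t$ and $W=\sigma(V_\omega-V_{\omega_*})$. By Lemma \ref{lem:bv}(c), for almost every $t$ we have $\mu_f^\omega(N)=0$ for all $f$ in a countable total subset of $L^2(Q)$. The singular part of $\mu_f^\omega$ is then carried by energies $E\notin N$ at which $\omega$ is resonant.

At such an energy choose $0\ne\psi\in\ker(1+KW)$. By \eqref{eq:SW}, the vectors $-G_*(E+i\eta)W\psi$ have a weak limit point $\varphi\in L^2$. It equals $\psi$ on $\bB$ and satisfies $(H_{\omega_*}-E)\varphi=-W\varphi$. Thus $E$ is an eigenvalue of $H_\omega$. There are only countably many eigenvalues, so $\mu_f^\omega$ is pure point below $E_1$. Stationarity extends this to every cell.

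Finally, let $H_\omega\varphi=E\varphi$ with $\varphi\ne0$ and $E<E_1$. Unique continuation gives $\chi_o\varphi\ne0$, so $E\notin N$. We have
\[
\varphi=-G_*(E+i\eta)W\varphi-i\eta\,G_*(E+i\eta)\varphi .
\]
The last term converges to the projection of $\varphi$ onto $\ker(H_{\omega_*}-E)$. By \eqref{eq:SW}, every element of this kernel vanishes on $\bB$, so the kernel is trivial. Using \eqref{eq:SW} once more gives $e^{2\rho d(o,\cdot)}\varphi\in L^2$.\qed

\subsection{Travelling between sparse wells -- proof of Proposition \ref{prop:FM}}

Put $\beta=64\rho^2+1$ and $L=\beta+E_1$, and assume $\sigma\ge L$. Call $x$ a \emph{well} if $\sigma\omega_{x,0}<L$, and let $I_x$ be the indicator of this event. In every other cell, $\sigma V\ge L$. For $\psi=G(z)f$, Kato's inequality gives
\[
(-\Delta+\beta)|\psi|\le|f|+L\sum_xI_x\chi_x|\psi| .
\]
The inverse of $-\Delta+\beta$ preserves positivity. Conjugating by exponential weights of slope $8\rho$ shows that
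\[
\|\chi_x(-\Delta+\beta)^{-1}\chi_{x'}\|\le Ce^{-8\rho d(x,x')}.
\]
Put $F=J_y^*$ and $a_x=\|\chi_xG(z)F\|_{\HS}$. Apply these bounds to the images under $F$ of an orthonormal basis, and use Minkowski's inequality. We obtain
\begin{equation}\label{eq:FM1}
a_x\le Ce^{-8\rho d(x,y)}+C\sum_{x'}e^{-8\rho d(x,x')}I_{x'}a_{x'} .
\end{equation}

We next show that wells remain rare when weighted by $a_x^{1/2}$. Fix $x$, and put $u=u_0(x^{-1}\cdot)$ and $t=\sigma\omega_{x,0}$. Let $t_*$ be an independent copy of $t$, and let $G_*$ be the resolvent with $t$ replaced by $t_*$. Then
\[
J_xGF=J_xG_*F-(t-t_*)\,(J_xu^{-1/2})\,(u^{1/2}Gu^{1/2})\,(u^{1/2}G_*F).
\]
Here $J_xu^{-1/2}$ is Hilbert--Schmidt, because $u\ge1$ on $B_x$. The variable $t$ has density $1/\sigma$, and $|t-t_*|\le\sigma$. Integrating over $t\in[0,L]$ with \eqref{eq:av2} gives
\[
\E\big[I_x\|J_xGF\|_{\HS}^{1/2}\big]\le C\sigma^{-1/2}\,\E\|\1_{x\bB}G_*F\|_{\HS}^{1/2}.
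\]
The operators $G_*$ and $G$ have the same law. Writing $b_x=\E a_x^{1/2}$ and using \eqref{eq:J}, we find
\[
\E\big[I_xa_x^{1/2}\big]\le C\sigma^{-1/2}\sum_{d(x,x')\le C}b_{x'}+C\,\1_{\{d(x,y)\le C\}}.
\]
Take square roots and expectations in \eqref{eq:FM1}. This gives
\[
b_x\le Ce^{-4\rho d(x,y)}+C\sigma^{-1/2}\sum_{x'}e^{-4\rho d(x,x')}b_{x'} .
\]
For fixed $\eta$, the family $(b_x)$ is bounded. For large $\sigma$, the kernel in the last sum has norm at most $1/2$ on $\ell^\infty(\Gamma)$. The same is true on $\ell^1(\Gamma)$ with weight $e^{\rho d(\cdot,y)}$, because $\sum_xe^{-3\rho d(o,x)}<\infty$. Iterating the inequality bounds $(b_x)$ by the corresponding Neumann series, which proves the proposition.\qed

\appendix

\section{Proof of Lemma \ref{lem:spread}}\label{sec:app}

Use the coordinates associated with $\zeta$, and put $g=(-\Delta-E)\psi=f+(i\eta-\sigma V)\psi$. Choose $\Phi\in C_c^\infty(\RR^{d-1})$ with $\Phi(0)=1$. Let $\Pi$ be the Fourier multiplier in $p$ with symbol $\Phi(\delta e^t\xi)$ at height $t$. We estimate $\psi-\Pi\psi$ and $\Pi\psi$ separately.

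\medskip
\emph{High frequencies.} Let $\check\Phi$ be the inverse Fourier transform of $\Phi$, so that $\int\check\Phi=1$. Then
\[
(\psi-\Pi\psi)(p,t)=\delta\int_0^1\!\!\int\check\Phi(q)\;q\cdot(e^t\nabla_p\psi)(p-s\delta e^tq,t)\,dq\,ds .
\]
We have $|e^t\nabla_p\psi|\le|\nabla\psi|$. The map $(p,t)\mapsto(p-s\delta e^tq,t)$ preserves volume, and by \eqref{eq:dist} it moves points by at most $2\log(1+|q|)$. Since $\check\Phi$ decays faster than any power,
\begin{equation}\label{eq:high}
\|\chi_x(\psi-\Pi\psi)\|\le C\delta\sum_{x'}e^{-3\rho d(x,x')}\|\chi_{x'}\nabla\psi\| .
\end{equation}

\emph{Low frequencies.} The function $v=e^{-\rho t}\psi$ satisfies
\[
-\partial_t^2v+(\rho^2-E)v-e^{2t}\Delta_pv=e^{-\rho t}g .
\]
Let $\theta(t)$ be a smooth step function, equal to $0$ for $t\le t_x-n-1$ and to $1$ for $t\ge t_x-n$. We take it to be a translate of a fixed function. Then $\theta=1$ on $xQ$, and $\theta v$ satisfies the same equation with right side
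\[
h=\theta e^{-\rho t}g-2\theta'\partial_tv-\theta''v .
\]
Take the Fourier transform in $p$ and solve the resulting ordinary differential equation upwards in $t$. This gives
\begin{equation}\label{eq:Volt}
\theta(t)\hat v(\xi,t)=-\int_{-\infty}^tS\big(t-t',e^{2t}|\xi|^2\big)\,\hat h(\xi,t')\,dt'.
\end{equation}
Here $S(r,\lambda)=k(0)$, where $k$ solves
\[
k''(s)=(\rho^2-E+\lambda e^{2s})k(s),\qquad k(-r)=0,\quad k'(-r)=1 .
\]
Since $E\ge\rho^2$, the solution for $\lambda=0$ is bounded by $s+r$. For $s\in[-r,0]$ and complex $\lambda$, variation of constants gives
\[
|k(s)|\le r+|\lambda|\int_{-r}^s|s'|e^{2s'}|k(s')|\,ds'.
\]
By Gr\"onwall's inequality, $|S(r,\lambda)|\le re^{|\lambda|/4}$. The function $S(r,\cdot)$ is entire. Cauchy's estimates therefore bound each derivative of the compactly supported symbol $\xi\mapsto\Phi(\delta\xi)S(r,|\xi|^2)$ by a constant times $r$. The constant depends on $\delta$ and on the order of the derivative.

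Multiply \eqref{eq:Volt} by $\Phi(\delta e^t\xi)$ and invert the Fourier transform. The kernel in $p$ is bounded by
\[
C_{\delta,N}\,(t-t')\,e^{-2\rho t}\big(1+e^{-t}|p-p'|\big)^{-N}
\]
for every $N$. We now restore the factor $e^{\rho t}$ and use $dp'dt'=e^{2\rho t'}d\mathrm{vol}$. For $(p,t)\in xQ$, the result is
\[
|\Pi\psi(p,t)|\le C_{\delta,N}\int_{t'<t}\frac{(t-t')\,e^{-\rho(t-t')}}{(1+e^{-t}|p-p'|)^N}\;e^{\rho t'}|h(p',t')|\,d\mathrm{vol}(p',t').
\]
We also have
\[
e^{\rho t'}|h|\le\1_{\{t'\ge t_x-n-1\}}|g|+C\,\1_{\{0\le t_x-n-t'\le1\}}\big(|\psi|+|\nabla\psi|\big).
\]
Replacing the two points by the centres of their cells changes $1+e^{-t}|p-p'|$ by a bounded factor. Take $N$ large, and use \eqref{eq:dist} for the term containing $g$. We obtain
\begin{align*}
\|\chi_x\Pi\psi\|\le{}&C_\delta ne^{-\rho n}\sum_{x'}\Theta_{\zeta,n}(x,x')\big(\|\chi_{x'}\psi\|+\|\chi_{x'}\nabla\psi\|\big)\\
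&+C_{\delta,n}\sum_{x'}e^{-3\rho d(x,x')}\|\chi_{x'}g\| .
\end{align*}
Add \eqref{eq:high} and remove the gradients by \eqref{eq:cacc}. This replaces each cell by boundedly many neighbouring cells, which is absorbed by enlarging $c_0$ and the constants. The resulting terms containing $f$ are covered by $\Theta_{\zeta,n}(x,x')\le C_ne^{-3\rho d(x,x')}+C_ne^{-d\cdot d(x,x')}$. To obtain the stated decay $e^{-3\rho d(x,x')}$ for these terms, keep the exponent $N\ge6\rho$ in place of $2d$ in the kernel multiplying $f$, as the pointwise bound permits. Finally, $|g|\le|f|+C(\sigma+\eta)|\psi|$, and the lemma follows.\qed

\end{document}
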